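\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\bn}{\mathbf n}
\newcommand{\bV}{\overline V}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}

\title[Density-one non-vanishing]{Density-one non-vanishing of sextic and icosahedral $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
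\begin{abstract}
Let $q$ be fixed and sufficiently large. We prove that the central value is nonzero for $100\%$ of the non-Kummer sextic Dirichlet $L$-functions over $\F_q[T]$ with local order six at every ramified prime. Hong recently obtained the proportion $e^{-e^{53}}$ for this family. We prove the same for every order that is not a prime power, and for tetrahedral, octahedral and icosahedral Artin $L$-functions of square-free conductor that are split at infinity. The main new tool is an $\ell$-adic anti-concentration theorem for twists with a common conductor. It controls all powers of $\ell$ by one statistic in characteristic $\ell$, which we evaluate by homological stability.
\end{abstract}
\maketitle

\section{Introduction}

In a natural family of $L$-functions that are not self-dual, almost all central values are expected to be nonzero. Over function fields central zeros do occur. The problem is to show that they have density zero when the constant field $\F_q$ is fixed and the conductor grows.

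Moments and one-level densities give positive proportions. David, Florea and Lal\'in obtained such results for non-Kummer cubic characters \cite{DFL21} and for characters of fixed order in the Kummer setting \cite{DFL25}. Hong \cite{Hong} treated non-Kummer cubic, quartic and sextic families, with the lower bound $e^{-e^{53}}$ for every admissible $q$.

A second approach counts torsion on Jacobians by means of Hurwitz spaces. Ellenberg, Li and Shusterman \cite{ELS} used it to bound the proportion of central zeros by a quantity that tends to zero as $q$ grows; see Kim \cite{Kim} for superelliptic curves. Even with the stability theorems of Landesman and Levy \cite{LL1,LL2}, each torsion level requires $q$ to be large in terms of that level. For fixed $q$ only finitely many levels are available, and the resulting proportion of non-vanishing is less than one.

Density one was reached for quadratic characters by Koymans, Pagano and Shusterman \cite{KPS}, and then by Shen \cite{Shen} over every global function field of odd characteristic. Both follow Smith's method \cite{Smith}, in which ramified primes are exchanged for others while the residual representation stays fixed.

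We consider families in which no such exchange is possible, because the residual representation determines the conductor. Put $K=\F_q(T)$. Let $\mathcal D_r(n)$ be the set of even primitive Dirichlet characters with conductor of degree $n$ and exact local order $r$ at every ramified prime. For $q\equiv5\pmod6$, the set $\mathcal D_6(2m)$ is the sextic family $\mathcal C_6(5m-5)$ of \cite{Hong}.

For $\overline G\in\{A_4,S_4,A_5\}$, let $\mathcal A_{\overline G}(n)$ be the set of isomorphism classes of Artin representations $\rho\colon\operatorname{Gal}(K^{\rm sep}/K)\to\GL_2(\C)$ with projective image $\overline G$ and square-free conductor of degree $n$, which are trivial on the decomposition groups at $\infty$. They are analogues of the exotic weight-one newforms of square-free level. A property holds for $100\%$ of a family if its proportion among the members with $n\le X$ tends to one as $X\to\infty$.

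\subsection{Main results}

\begin{theorem}\label{thm:sextic}
Suppose that $r>1$ is not a prime power. There is $q_0(r)$ such that, for each $q\ge q_0(r)$ prime to $r$, one has $L(1/2,\chi)\ne0$ for $100\%$ of the characters in $\mathcal D_r$. For $q\ge q_0(6)$ with $q\equiv5\pmod 6$,
\[
 \lim_{\substack{g\to\infty\\5\mid g}}
 \frac{\#\{\chi\in\mathcal C_6(g):L(1/2,\chi)\ne0\}}{|\mathcal C_6(g)|}=1.
\]
\end{theorem}

\begin{theorem}\label{thm:exotic}
There is an absolute constant $q_0$ such that, for each $q\ge q_0$ prime to $30$ and each $\overline G\in\{A_4,S_4,A_5\}$, one has $L(1/2,\rho)\ne0$ for $100\%$ of the representations in $\mathcal A_{\overline G}$.
\end{theorem}

We know of no earlier density-one theorem, with $q$ fixed, for a family of Artin $L$-functions whose non-solvable projective representation varies.

Both results follow from one statement. Let $\ell$ be an odd prime. Let $\OO$ be the ring of integers of a finite extension of $\mathbb Q_\ell$ containing a primitive $\ell$th root of unity $\zeta$, with uniformizer $\pi$ and residue field $k$. Let $V$ be a free $\OO$-module of finite rank, $\bV=V/\pi V$, and $G\subset\GL(V)$ a finite group. Let $c=c_1\cup\dots\cup c_h$ be a union of nontrivial conjugacy classes that generates $G$ and is closed under powers prime to $|G|$. A \emph{reflection} is an element $g$ of finite order for which $g-1$ has rank one. We assume:
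\begin{enumerate}
\item[(H1)] $\bV$ is irreducible, and $G$ contains a nontrivial scalar and a reflection, both of order prime to $\ell$;
\item[(H2)] for each $g\in c$, the rank of $g-1$ is the same on $V$ and on $\bV$;
\item[(H3)] the scalar $\zeta$ lies in $G$, and there is $g_0\in c$ such that $\zeta g_0$ lies in $c$ and is not conjugate to $g_0$.
\end{enumerate}
Let $\FF(n)$ be the set of continuous surjections $\rho\colon\operatorname{Gal}(K^{\rm sep}/K)\to G$ that are trivial at $\infty$, whose nontrivial inertia groups are generated by elements of $c$, and whose ramified primes have total degree $n$. Write $\mathcal L(u,\rho)\in\OO[u]$ for the Artin $L$-function in the variable $u=q^{-s}$. Let $b$ be the number of orbits of $g\mapsto g^q$ on $\{c_1,\dots,c_h\}$.

\begin{theorem}\label{thm:main}
Assume \textup{(H1)--(H3)}. There is $q_0=q_0(G,\OO)$ such that, for each $q\ge q_0$ prime to $|G|$ and each $u\in\OO^\times$,
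\begin{equation}\label{eq:main}
 \lim_{m\to\infty}\ \limsup_{n\to\infty}
 \frac{\#\{\rho\in\FF(n):\mathcal L(u,\rho)\in\pi^m\OO\}}{n^{b-1}q^n}=0.
\end{equation}
Moreover $|\FF(n)|\gg n^{b-1}q^n$ for all large multiples $n$ of a fixed integer. In particular, $\mathcal L(u,\rho)\ne0$ for $100\%$ of the family.
\end{theorem}

Thus the $\ell$-adic valuation of the central value is bounded in probability. We do not compute $q_0$ or a rate of convergence, and we prove nothing for small $q$. Condition (H2) excludes characters of prime-power order, so the cubic and quartic families of \cite{Hong} are not covered.

\subsection{Method of proof}

By (H3), we may twist $\rho$ by a character of order $\ell$ at one of its own ramified primes without leaving the family. We call this a \emph{flip}. For sextic characters it conjugates one local component. The flips at a set $W$ of primes form a cube $\{0,1\}^W$. On this cube the $L$-value is the determinant of a matrix of polynomials whose terms of degree $i$ are divisible by $(\zeta-1)^i$. Congruences of this shape also underlie Smith's method and the horizontal $p$-adic $L$-functions of Kriz and Nordentoft \cite{KN}.

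To bound the valuation of the determinant, we gain a factor $1/\ell$ at each of a sequence of $\ell$-adic digits, as in \cite{Smith,KPS,Shen}. In those works every digit needs a new equidistribution theorem. Our main observation is that the quadratic term modulo $\pi$ is enough. If it is quasi-random, its divided powers force equidistribution at infinitely many digits.

The quadratic term is governed by a Hurwitz space for one fixed finite group. We show that its quasi-randomness follows from the nontriviality of a rank-one local system on that space, and we verify this with an explicit braid. Since only finitely many groups occur, a single $q_0$ suffices.

Section~\ref{sec:prelim} collects the facts on Hurwitz spaces. Section~\ref{sec:cube} proves the anti-concentration theorem, and Section~\ref{sec:flips} constructs the matrix to which it applies. Section~\ref{sec:quadratic} treats the quadratic term and proves Theorem~\ref{thm:main}. The two applications are in Sections~\ref{sec:sextic} and~\ref{sec:exotic}.

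\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and the family}

Throughout, $q$ is prime to $|G|$. Implied constants may depend on $G$, $\OO$ and $q$. We write $|P|=q^{\deg P}$, $\tr=\tr_{k/\F_\ell}$, $e(t)=\exp(2\pi it)$ for $t\in\mathbb Q_\ell/\Z_\ell$, and $e_\ell(t)=e(t/\ell)$ for $t\in\F_\ell$.

A compatible choice of roots of unity gives a generator $\tau_x$ of tame inertia at each $x\in\mathbb A^1(\overline\F_q)$. The \emph{colour} of a branch point $x$ of $\rho$ is the class of $\rho(\tau_x)$. The vector $\bn=(n_1,\dots,n_h)$ counting the branch points of each colour is constant on the $b$ orbits of colours. We consider only such vectors, put $n=\sum n_j$, and write $\FF(\bn)$ for the corresponding part of $\FF(n)$. Unless stated otherwise, $o(\cdot)$ refers to the limit $\min n_j\to\infty$.

Since $\rho$ is trivial at $\infty$, its geometric image is $G$. Hence $\FF(\bn)=\mathcal X_\bn(\F_q)$, where $\mathcal X_\bn$ is the Hurwitz variety of connected $G$-covers of $\mathbb P^1$ with a marked unramified point above $\infty$. It is finite \'etale over the coloured configuration space $\mathcal C_\bn$ of $\mathbb A^1$.

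We shall also single out branch points. Fix multiples $e_1,\dots,e_a$ of $|G|!$, and a colour for each index. Let $\mathcal C^\sharp\to\mathcal C_\bn$ be the cover whose $\F_q$-points are configurations together with points $x_1,\dots,x_a$ in them, of these degrees and colours, above distinct primes. Geometrically, the $d=\sum e_i$ conjugates of these points are \emph{labelled}, and the other points are called \emph{ordinary}. The $\F_q$-structure is twisted by a permutation of the labels with cycles of lengths $e_i$. For a cover $Z$ of $\mathcal C_\bn$, we write $Z^\sharp$ for its pullback.

Over $\C$, a marked $\Gamma$-cover is a tuple of elements of $\Gamma$ with product one. Components are orbits under the braid moves $(g,g')\mapsto(gg'g^{-1},g)$. If $|\Gamma|$ is prime to $q$, components and $\ell$-adic cohomology are the same over $\overline\F_q$ as over $\C$. This holds for the Hurwitz space and for all intermediate covers of the configuration space; see \cite[Proposition~7.7]{EVW} and \cite[\S\S10--11]{LWZB}. We use this comparison without further comment.

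\subsection{Homological stability}

Let $H$ be a finite group, let $c'_1,\dots,c'_h$ be distinct conjugacy classes of $H$, and let $N$ be the subgroup they generate. Let $C_1,\dots,C_d$ be any further classes. Consider the tuples that generate $H$, with $n_j\ge1$ ordinary entries in $c'_j$ and with $i$th labelled entry in $C_i$. No condition is put on the product. They define a cover $\Hur$ of the labelled, coloured configuration space. Let $\Hur'$ be the cover obtained by recording only the $N$-conjugacy class of each entry.

\begin{theorem}[Landesman and Levy]\label{thm:LL}
There is a constant $I$, depending only on $|H|$, with the following properties.
\begin{enumerate}
\item[(a)] If $n_j>I(i+1)$, adjoining an entry from $c'_j$ induces an isomorphism on $H_i(\Hur,\Z)$.
\item[(b)] If $\min n_j>I(i+1)$, the map from any component of $\Hur$ onto its image in $\Hur'$ is an isomorphism on $H_i(\,\cdot\,,\mathbb Q)$.
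\end{enumerate}
\end{theorem}

Part (a) is \cite[Theorem~1.4.1]{LL1} for the rack $\bigsqcup c'_j\sqcup\bigsqcup C_i$. Part (b) is \cite[Theorem~1.4.6]{LL2}, applied to $c'_1,\dots,c'_h$ in turn. In both references the constants depend only on the size of the class being stabilized and on the orders of its elements. In particular, $I$ is independent of $d$.

The configuration space of $n'$ points has a cell model with at most $2^{n'}$ cells, and $\Hur$ has degree at most $(n')^d|H|^{n'}$ over it. By (a), we may assume $n_j\le I(i+1)+1$ when computing $H_i$. Therefore
\begin{equation}\label{eq:betti}
 \dim H^i(\Hur)\le C(d,|H|)\,C_0^{\,i}\qquad\text{for all }\bn,
\end{equation}
where $C_0$ depends only on $|H|$. All groups used below have order bounded in terms of $G$ and $\OO$. We choose $q_0\ge4C_0^2$ for each of them.

We then argue as in \cite{EVW}. Consider a local system with finite monodromy on a smooth $n$-dimensional variety over $\F_q$, whose Betti numbers satisfy \eqref{eq:betti}. By the trace formula, Poincar\'e duality and Deligne's bounds, degree $i$ contributes $O_d(C_0^iq^{n-i/2})$ to the sum of its Frobenius traces. This sum is therefore $O_d(q^n)$. It is $o(q^n)$ if each fixed cohomology group eventually vanishes.

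\subsection{Braid moves}

The following observations go back to Conway and Parker; see \cite[Appendix]{FV}. A \emph{block} is a string of consecutive entries with product one.

\begin{lemma}\label{lem:moves}
\textup{(i)} A block can be moved to any position without changing any entry. It can also be conjugated by any element of the group generated by the other entries, without changing those entries.

\textup{(ii)} Fix a word in $\bigcup c'_j$. If $\min n_j$ is large, every orbit contains a tuple that begins with this word, in ordinary entries, and whose remaining entries generate $H$.
\end{lemma}
\begin{proof}
A block $B$ can pass an entry $g$ in two ways. One changes nothing, and the other conjugates $B$ by $g^{\pm1}$. This proves (i).

For (ii), some element of each class occurs many times. Gathering equal entries, one class at a time, gives as many blocks $(g,\dots,g)$ of length $|H|$ as we wish in each class. The entries outside any one block generate $H$, so by (i) we may prescribe $g$ in each block, keeping a spare copy of each original block. Choose one block for each letter of the word. Put the first at the front, insert the second after the first entry of the first, and continue in this way.
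\end{proof}

\subsection{Counting the family}

Introduce a variable $x_o$ for each orbit $o$ of colours. The generating series of $|\mathcal C_\bn(\F_q)|$ is
\[
 \prod_P\Bigl(1+\sum_{o:\ |o|\,\mid\,\deg P}|o|\,x_o^{\deg P/|o|}\Bigr).
\]
It equals $\prod_o(1-q^{|o|}x_o)^{-1}$ times a product that converges for $|x_o|<q^{-|o|/2}$ and is positive at $x_o=q^{-|o|}$. Thus $|\mathcal C_\bn(\F_q)|\asymp q^n$ when $\min n_j$ is large. Now fix points above finitely many distinct primes $P$ of degree divisible by $|G|!$. Changing the Euler factors at these primes shows that the colours at these points are asymptotically independent, and that each colour has limiting probability
\begin{equation}\label{eq:local}
 1/(|P|+h).
\end{equation}

\begin{lemma}\label{lem:count}
The variety $\mathcal X_\bn$ has $O(1)$ geometric components, and $|\FF(\bn)|\ll q^n$, uniformly in $\bn$. If $Z$ is a geometric component defined over $\F_q$, then for fixed labelling data
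\begin{equation}\label{eq:sharp}
 |Z^\sharp(\F_q)|=|\mathcal C^\sharp(\F_q)|+o(q^n).
\end{equation}
Finally, $|\FF(n)|\ll n^{b-1}q^n$, and $|\FF(n)|\gg n^{b-1}q^n$ for large multiples $n$ of a fixed integer.
\end{lemma}
\begin{proof}
The upper bounds follow from \eqref{eq:betti}, after discarding classes with $n_j=0$.

We next show that $Z^\sharp$ is geometrically connected. Use Lemma~\ref{lem:moves} to insert a block of copies of $t^{-1}$ after each labelled entry $t$. The pair $(t,t^{-1})$ is a block. Conjugate it to a fixed pair depending only on the colour of $t$, and move it to the end. Thus every orbit contains an ordinary generating tuple followed by a fixed sequence of pairs. Forgetting the labels and applying Theorem~\ref{thm:LL}(a) with $i=0$, we see that $Z$ determines the orbit of the ordinary tuple. This proves connectedness.

Here $H=N=G$, so $\Hur'$ is the configuration space. By Theorem~\ref{thm:LL}(b), the map $Z^\sharp\to\mathcal C^\sharp$ is eventually an isomorphism on each cohomology group. This gives \eqref{eq:sharp}.

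The description of Frobenius on components in \cite[\S12]{LWZB} gives a component defined over $\F_q$ whenever all $n_j$ are large multiples of a suitable integer depending on $G$. There are $\gg n^{b-1}$ such vectors when $n$ is large and suitably divisible. Apply \eqref{eq:sharp} with no labels.
\end{proof}

\section{Determinants on a cube}\label{sec:cube}

Let $W$ be a finite set, and let $y$ be uniform in $\{0,1\}^W$. For $S\subset W$, put $y_S=\prod_{P\in S}y_P$.

\subsection{Equidistribution from the quadratic term}

We detect congruences by binomial coefficients, a device familiar from proofs of the Ax--Katz theorem such as \cite{Wilson}.

\begin{lemma}\label{lem:poly}
For $j\ge1$ and $\eta>0$ there is an integer $t$ with the following property. Let $f=\sum_Sf_Sy_S$, where
\[
 f_S\in\Z_\ell,\qquad v_\ell(f_S)\ge\frac{|S|-2}{\ell-1}.
\]
Suppose that $P_1,Q_1,\dots,P_t,Q_t\in W$ are distinct and that, among the pairs of these elements, $f_{\{P,Q\}}$ is a unit exactly for the pairs $\{P_i,Q_i\}$. Then $|\E\,e(f(y)/\ell^j)|\le\eta$.
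\end{lemma}
\begin{proof}
Fixing the other variables preserves the hypotheses, so assume $|W|=2t$. Put $\nu=\ell^j$. We prove that
\begin{equation}\label{eq:upper}
 \Pr(f\equiv0\bmod\nu)\le\nu^{-1}+(1-\nu4^{1-\nu})^{\lfloor t/(\nu-1)\rfloor}.
\end{equation}
The same bound then holds for each of the $\nu$ residue classes, by changing $f_\emptyset$. Hence $f$ is as close to uniform modulo $\nu$ as we wish when $t$ is large.

On the cube we have the identity of power series
\[
 (1+X)^{f(y)}=\prod_S\Bigl(1+y_S\bigl((1+X)^{f_S}-1\bigr)\Bigr).
\]
Reduce it modulo $\ell$. If $v_\ell(f_S)=i$, then $(1+X)^{f_S}-1$ is divisible by $X^{\ell^i}$. For $i\ge1$ we have $|S|\le2+i(\ell-1)<2\ell^i$. Consequently every term $y_SX^m$ with $m\ge1$ in a factor has $|S|<2m$, except for the terms $z_iX$, where $z_i=f_{\{P_i,Q_i\}}y_{P_i}y_{Q_i}$. It follows that
\[
 \binom{f(y)}m\equiv\sigma_m(z_1,\dots,z_t)+(\text{terms of degree less than }2m)\pmod\ell,
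\]
where $\sigma_m$ is the elementary symmetric polynomial.

If $\nu\mid f(y)$, these binomial coefficients vanish modulo $\ell$ for $1\le m<\nu$. Filter the ring of $\F_\ell$-valued functions on the set of such $y$ by degree, and pass to leading forms. The size of this set is then at most
\[
 \dim B/(\sigma_1,\dots,\sigma_{\nu-1})B,\qquad B=\F_\ell[y_P:P\in W]/(y_P^2).
\]

Let $D$ be the Hopf algebra dual to $\F_\ell[X]/(X^\nu)$, with $X$ primitive. It has a basis $\gamma_0,\dots,\gamma_{\nu-1}$ with
\[
 \gamma_m\gamma_{m'}=\binom{m+m'}m\gamma_{m+m'},\qquad
 \Delta\gamma_m=\sum_i\gamma_i\otimes\gamma_{m-i},
\]
where $\gamma_m=0$ for $m\ge\nu$. It is local and self-injective, with socle spanned by $\gamma_{\nu-1}$. Write $B=\bigotimes B_i$, where $B_i$ involves $y_{P_i}$ and $y_{Q_i}$. On $B_i$, let $\gamma_1$ act by $z_i$ and let $\gamma_m$ act by zero for $m\ge2$. Then $\gamma_m$ acts on $B$ by $\sigma_m$.

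A product of $\nu-1$ of the $B_i$ has dimension $4^{\nu-1}$, and the socle of $D$ acts nontrivially on it. It therefore has a free summand of dimension $\nu$. Over a Hopf algebra, the tensor product of a free module with any module is free. Hence $B$ is the sum of a free module and a module of dimension at most $(1-\nu4^{1-\nu})^{\lfloor t/(\nu-1)\rfloor}4^t$. The free part contributes at most $4^t/\nu$ to the quotient above. This proves \eqref{eq:upper}.
\end{proof}

\subsection{Matrices}

Put $\lambda=\zeta-1$, $\ep_P=\lambda y_P$ and $\ep_S=\prod_{P\in S}\ep_P$. The functions
\[
 A=\bigoplus_{S\subset W}\OO\,\ep_S
\]
on the cube form a reduced local ring, in which $\ep_P^2=\lambda\ep_P$. Its maximal ideal $\mathfrak m$ is generated by $\pi$ and the $\ep_P$. For $M=\sum M_S\ep_S\in\Mat_s(A)$ and $v,w\in k^s$, define
\begin{equation}\label{eq:beta}
 \beta_{v,w}(P,Q)=\tr\bigl(w^{\mathsf T}M_{\{P,Q\}}v\bigr)\quad(P\ne Q),\qquad\beta_{v,w}(P,P)=0.
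\end{equation}
The box norm of a function $F$ on $W\times W$ is given by
\[
 \|F\|_\square^4=\E_{P,P',Q,Q'}F(P,Q)\overline{F(P',Q)F(P,Q')}F(P',Q').
\]
We call $(v,w)$ \emph{$\delta$-uniform} if $\|e_\ell(a\beta_{v,w})\|_\square\le\delta$ for all $a\in\F_\ell^\times$.

\begin{proposition}\label{prop:cube}
Given $s_0$ and $\varepsilon>0$, there are $\delta>0$ and $m$ with the following property. Let $s\le s_0$, $|W|\ge1/\delta$ and $M\in\Mat_s(A)$. Suppose that for all nonzero $v,w\in k^s$ there is $\kappa\in k^\times$ such that $(v,\kappa w)$ is $\delta$-uniform. Then
\[
 \Pr\bigl(\det M(y)\in\pi^m\OO\bigr)\le\varepsilon.
\]
\end{proposition}
\begin{proof}
Choose $J>s_0$ with $\binom J{s_0}\ell^{s_0-J}<\varepsilon/2$. For $1\le j\le J$, define $m_j$ by $\pi^{m_j}\OO=\ell^{j-1}\lambda^2\OO$. Choose a $\Z_\ell$-linear map $\varphi\colon\lambda^2\OO\to\Z_\ell$ with $\varphi(\lambda^2x)\equiv\tr(x\bmod\pi)\pmod\ell$, and extend it $\mathbb Q_\ell$-linearly. Since $\varphi(\lambda^3\OO)\subset\ell\Z_\ell$ and $\ell\OO=\lambda^{\ell-1}\OO$ with $\ell\ge3$, we have
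\begin{equation}\label{eq:phi}
 \varphi(\lambda^i\OO)\subset\ell^{\lceil(i-2)/(\ell-1)\rceil}\Z_\ell\qquad(i\ge1).
\end{equation}
The character $\chi_j(x)=e(\varphi(x)/\ell^j)$ is trivial on $\pi^{m_j+1}\OO$ but not on $\pi^{m_j}\OO$.

Let $\eta>0$. We claim that, if $\delta$ is small in terms of $J$ and $\eta$, then
\begin{equation}\label{eq:bias}
 \bigl|\E\,\chi_j(\Tr\Xi M(y))\bigr|\le\eta\qquad(j\le J)
\end{equation}
whenever $\Xi\in\Mat_s(\OO)$ reduces to $avw^{\mathsf T}$, with $a\in\F_\ell^\times$ and $(v,w)$ a $\delta$-uniform pair. Indeed, by \eqref{eq:phi} the polynomial $f=\varphi(\Tr\Xi(M(y)-M(0)))$ satisfies the valuation conditions of Lemma~\ref{lem:poly}. Its quadratic coefficients reduce to $a\beta_{v,w}(P,Q)$.

To find the required pairs, we use the counting argument for quasi-random graphs \cite{CGW}. Choose $2t$ elements of $W$ independently. Every nontrivial character of the $\binom{2t}2$ values of $\beta_{v,w}$ on their pairs has mean at most $\delta$ in modulus. To see this, fix all elements except the two in a pair on which the character is nontrivial, and apply Cauchy--Schwarz twice. So any prescribed values occur, on distinct elements, with probability at least $\ell^{-\binom{2t}2}-\delta-\binom{2t}2/|W|$. This is positive for small $\delta$, and Lemma~\ref{lem:poly} gives \eqref{eq:bias}.

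Let $s_i(y)$ be the number of elementary divisors of $M(y)$ that are divisible by $\pi^i$. It depends only on $M(y)$ modulo $\pi^i$. Let $E_j$ be the event that $s_{m_j+1}(y)=s_{m_j}(y)\ge1$.

Fix a matrix $X$ modulo $\pi^{m_j}$ with $s_{m_j}(X)\ge1$. Choose primitive $v,w\in\OO^s$ with $Xv\equiv0$ and $w^{\mathsf T}X\equiv0$ modulo $\pi^{m_j}$. After scaling $w$ by a unit, their reductions form a $\delta$-uniform pair. If $M(y)\equiv X$ and $E_j$ holds, then the Smith normal form shows that $w^{\mathsf T}M(y)v\in\pi^{m_j+1}\OO$. Therefore
\[
 \Pr(M\equiv X,\ E_j)\le\frac1\ell\sum_{a=0}^{\ell-1}\E\Bigl[1_{M\equiv X}\,\chi_j\bigl(a\,w^{\mathsf T}Mv\bigr)\Bigr].
\]
The indicator is an average of the characters $\chi_j(\Tr\Xi(M-X))$ with $\Xi\equiv0\pmod\pi$. By \eqref{eq:bias}, each term with $a\ne0$ is at most $\eta$ in modulus. Thus
\[
 \Pr(M\equiv X,\ E_j)\le\ell^{-1}\Pr(M\equiv X)+\eta.
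\]

The events $E_i$ with $i<j$ depend only on $M$ modulo $\pi^{m_j}$. Summing over $X$ and iterating, we find that any $J-s_0$ given events $E_j$ hold together with probability at most $\ell^{s_0-J}+J|k|^{m_Js_0^2}\eta$. The sequence $s_i(y)$ is nonincreasing and at most $s_0$. So if $s_{m_J+1}(y)\ge1$, at least $J-s_0$ of the events hold. For small $\eta$ this has probability at most $\varepsilon$. Otherwise $\det M(y)$ has valuation at most $s_0m_J$, and we take $m=s_0m_J+1$.
\end{proof}

\section{Flips}\label{sec:flips}

\subsection{The cube through a representation}

Let $\PP$ be the set of primes whose degree is divisible by $|G|!$ and is at most a fixed bound. For each $P\in\PP$, choose a geometric point $x_P$ above $P$, uniformly and independently. We write $\E_x$ for the average over these choices. Put
\[
 W=W(\rho,x)=\{P\in\PP:\rho(\tau_{x_P})\text{ is conjugate to }g_0\text{ or to }\zeta g_0\}.
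\]
Since $\ell(\ell-1)$ divides $\deg P$, the characters of order $\ell$ modulo $P$ exist and are even. For $P\in W$, let $\psi_P=\zeta^{a_P}$ be the one with $\psi_P(\tau_{x_P})=\zeta$ in the first case and $\psi_P(\tau_{x_P})=\zeta^{-1}$ in the second. Define
\[
 \rho_y=\rho\otimes\prod_{P\in W}\psi_P^{y_P}\qquad(y\in\{0,1\}^W).
\]

Let $\FF'(n)\subset\FF(n)$ consist of those $\rho$ that have a branch point of every colour away from $\PP$. For such $\rho$, the image of $\rho_y$ generates $G$ together with $\zeta$, so it is normal. It meets every $c_j$, so it equals $G$. Thus $\rho_y\in\FF'(n)$. By (H3), for each $x$ the cubes $\{\rho_y\}$ partition $\FF'(n)$.

\subsection{The matrix}

The character $\Psi=\prod_{P\in W}(1+y_P(\psi_P-1))$ takes values in $A^\times$, and
\begin{equation}\label{eq:Psi}
 \Psi\equiv\prod_{P\in W}(1+\ep_Pa_P)\pmod{\pi A}.
\end{equation}
For an $A$-algebra $R$ that is finite over $\OO$, let $V_R$ be $V\otimes_\OO R$ with the action $\rho\otimes\Psi$. Put
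\[
 \HH_R=H^1(\mathbb P^1_{\overline\F_q},j_*V_R),
\]
where $j$ is the inclusion of the unramified locus.

\begin{lemma}\label{lem:free}
The $A$-module $\HH_A$ is free, and $\HH_R=\HH_A\otimes_AR$.
\end{lemma}
\begin{proof}
Let $\tau$ generate inertia at a branch point. At each vertex $y$, it acts through an element of $c$. By (H2), the rank of $\tau-1$ at each vertex equals its rank on $\bV$. Since $A$ is reduced and local, the cokernel of $\tau-1$ on $V_A$ is free. Its kernel is therefore a direct summand and commutes with base change. So $j_*V_A$ is flat, and $j_*V_R=j_*V_A\otimes_AR$.

By (H1), $\bV$ has no invariants or coinvariants. Hence $j_*\bV$ has cohomology only in degree one. The perfect complex $R\Gamma(j_*V_A)$ is thus a free module placed in degree one.
\end{proof}

We normalize $L$-functions by geometric Frobenius $F$. Then $\mathcal L(u,\rho_y)$ is the value at $y$ of $\det(1-uF\mid\HH_A)$. Put
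\[
 s=s(\rho)=\dim_k\ker(1-uF\mid\HH_k).
\]
Row and column operations over $A$ turn $1-uF$ into $\operatorname{diag}(1,M)$, with $M\in\Mat_s(\mathfrak m)$. Thus
\begin{equation}\label{eq:det}
 \mathcal L(u,\rho_y)\in\OO^\times\cdot\det M(y).
\end{equation}
These operations identify $k^s$ with the fixed vectors of $uF$ in $\HH_k$, and also with the fixed vectors in the dual $\HH_k^\vee$.

\subsection{Cocycles as covers}

A class in $\HH_R$ is represented by a \emph{parabolic} cocycle, that is, one whose restriction to each inertia group is a coboundary. Poincar\'e duality gives the same description of the dual of $\HH_R$ for the self-injective rings used below, with coefficients in $V_R^\vee$. Here we fix a trivialization of the Tate twist over $\overline\F_q$. Cocycles are homomorphisms to a semidirect product, so they are parameterized by Hurwitz spaces. The next lemma shows that no new colours appear.

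\begin{lemma}\label{lem:groups}
Let $\Theta$ be a finite abelian group. Let $\mathbf M$ be a finite $\F_\ell[G\times\Theta]$-module which, as a $G$-module, is a direct sum of copies of $\bV$ and $\bV^\vee$. Let $H\subset\mathbf M\rtimes(G\times\Theta)$ surject onto $G\times\Theta$, and put $\Lambda=H\cap\mathbf M$. After conjugation by an element of $\mathbf M$,
\[
 H=\Lambda\rtimes(G\times\Theta).
\]
The elements of $H$ that are $\mathbf M$-conjugate to an element of $c_j$ form a single class $c'_j$, both in $H$ and in $N=\Lambda\rtimes G$. These classes generate $N$.
\end{lemma}
\begin{proof}
Let $z_0$ be the scalar in (H1). It is central, and $z_0-1$ is invertible on $\mathbf M$. So $H^1(G\times\Theta,\mathbf M/\Lambda)=0$, which gives the first assertion.

By (H1), $\mathbf M$ is a semisimple $\F_\ell[G]$-module. Hence $\Lambda\cap(g-1)\mathbf M=(g-1)\Lambda$, and
\[
 c'_j=\{(x,g):g\in c_j,\ x\in(g-1)\Lambda\}.
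\]
This is a single class of $N$, and it is stable under $\Theta$. Finally, $\Lambda$ has no $G$-coinvariants, so it is the sum of the $(g-1)\Lambda$ with $g\in c$.
\end{proof}

There are boundedly many choices for $H$ and for the classes of the labelled entries. Therefore \eqref{eq:betti} holds for the whole space of parabolic cocycles with values in $\mathbf M$, and for every cover that it dominates.

Put $\mu=\sum_{P\in\PP}2/(|P|+h)$. This tends to infinity with the bound defining $\PP$. We assume $\mu\ge1$.

\begin{lemma}\label{lem:moments}
If $\min n_j$ is large in terms of $\PP$, then, with sums over $\rho\in\FF(\bn)$,
\[
 \sum_\rho|k|^{8s(\rho)}\ll q^n,\qquad
 \sum_\rho\E_x(|W|-\mu)^2\ll\mu q^n,\qquad
 \sum_\rho\E_x|W|^6\ll\mu^6q^n.
\]
The implied constants are independent of $\PP$.
\end{lemma}
\begin{proof}
The first sum counts the $\F_q$-points of the cover of $\mathcal X_\bn$ with fibre $\HH_k^8$, on which Frobenius acts by $uF$. Apply Lemma~\ref{lem:groups} with $\mathbf M=\bV^8$ and $\Theta=1$.

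On a component $Z$, each factorial moment of $|W|$ is a fixed linear combination of the numbers $|Z^\sharp(\F_q)|$. By \eqref{eq:sharp} and \eqref{eq:local}, the moments of $|W|$ converge to those of a sum of independent Bernoulli variables of total mean $\mu$. Since there are $O(1)$ components, the other two bounds follow.
\end{proof}

\section{The quadratic term}\label{sec:quadratic}

\subsection{Admissible pairs}

Cocycles representing $v\in\HH_k$ and $w\in\HH_k^\vee$ define a homomorphism from the geometric fundamental group to $(\bV\oplus\bV^\vee)\rtimes G$. Let $\Lambda_0$ be the intersection of its image with $\bV\oplus\bV^\vee$. This group does not depend on the cocycles and is unchanged by braid moves. We call $(v,w)$ \emph{admissible} if
\[
 \tr\langle x,x^*\rangle\ne0\quad\text{for some }(x,x^*)\in\Lambda_0.
\]
This property is preserved when $w$ is multiplied by an element of $\F_\ell^\times$.

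\begin{lemma}\label{lem:admissible}
If $v$ and $w$ are nonzero, then $(v,\kappa w)$ is admissible for some $\kappa\in k^\times$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:groups}, we may take the cocycles to have values in $\Lambda_0$. Both projections of $\Lambda_0$ are therefore nonzero. They are $G$-stable, so they span $\bV$ and $\bV^\vee$ over $k$.

Let $g_1$ be the reflection in (H1). A group is not the union of two proper subgroups, so some $(x,x^*)\in\Lambda_0$ has $(g_1-1)x\ne0$ and $(g_1-1)x^*\ne0$. These two vectors span the nontrivial eigenlines of $g_1$, which are dual to each other. Their pairing is thus nonzero, and a suitable multiple of it has nonzero trace.
\end{proof}

For an admissible pair $v,w\in k^s$ and $P\in W$, put $\iota(P)=(M_{\{P\}}v,\,w^{\mathsf T}M_{\{P\}})\in k^{2s}$. With $\beta=\beta_{v,w}$, define
\begin{align}\label{eq:X}
 X(P,P',Q,Q')=|k|^{2s}\sum_{(v,w)\text{ admissible}}
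 &1_{\iota(P)=\iota(P')}\,1_{\iota(Q)=\iota(Q')}\notag\\
 &\times e_\ell\bigl(\beta(P,Q)-\beta(P',Q)-\beta(P,Q')+\beta(P',Q')\bigr).
\end{align}

\begin{proposition}\label{prop:cancel}
For fixed $\PP$,
\[
 \sum_{\rho\in\FF(\bn)}\E_x\sum_{\substack{P,P',Q,Q'\in W\\ \text{distinct}}}X(P,P',Q,Q')=o(q^n).
\]
\end{proposition}

The proof occupies the next three subsections.

\subsection{A rank-one local system}

Fix the degrees of the four primes and the colours of the four chosen points. There are finitely many choices. For each, the sum in question is a constant multiple of a sum over $\mathcal X_\bn^\sharp(\F_q)$. A tame abelian cover of $\mathbb P^1$ marked at $\infty$ is determined by its local monodromies. Hence the four characters $\psi_P,\psi_{P'},\psi_Q,\psi_{Q'}$ come from families of cyclic covers over $\mathcal X_\bn^\sharp$.

Put
\[
 R=k[\ep_1,\ep_2]/(\ep_1^2,\ep_2^2),\qquad R_1=R/\ep_2R,\qquad\theta_i=1+\ep_i.
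\]
Map $A$ to $R$ by sending $\ep_P,\ep_{P'},\ep_Q,\ep_{Q'}$ to $\ep_1,-\ep_1,\ep_2,-\ep_2$, and the other generators to zero. By \eqref{eq:Psi}, the character $\Psi$ becomes $\theta_1^{a_P-a_{P'}}\theta_2^{a_Q-a_{Q'}}$. By tameness, $\HH_R$ and $\HH_{R_1}$ are locally constant sheaves on $\mathcal X_\bn^\sharp$. We twist them so that Frobenius acts by $uF$. Define $\tr_1\colon R_1\to\F_\ell$ by $\tr_1(t+\ep_1t')=\tr t'$.

Let $Y\to\mathcal X_\bn^\sharp$ be the finite \'etale cover parameterizing pairs $(\tilde v,\tilde w)\in\HH_{R_1}\times\HH_{R_1}^\vee$. By Lemma~\ref{lem:free}, the lifts $\hat v\in\HH_R$ of $\tilde v$ form a torsor under $\ep_2\HH_R\simeq\HH_{R_1}$. Push this torsor out along the character
\[
 \xi\longmapsto e_\ell\bigl(\tr_1\langle\xi,\tilde w\rangle\bigr).
\]
We obtain a rank-one local system $\mathcal N$ on $Y$. At an $\F_q$-point, both $\tilde v$ and $\tilde w$ are fixed by $uF$. The trace of Frobenius on $\mathcal N$ is then $e_\ell(\pm\tr_1\langle(1-uF)\hat v/\ep_2,\tilde w\rangle)$, with a sign depending only on conventions.

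We compute this trace using $M$. Its image over $R$ is $\ep_1M_1+\ep_2M_2+\ep_1\ep_2M_{12}$, where
\begin{gather*}
 M_1=M_{\{P\}}-M_{\{P'\}},\qquad M_2=M_{\{Q\}}-M_{\{Q'\}},\\
 M_{12}=M_{\{P,Q\}}-M_{\{P',Q\}}-M_{\{P,Q'\}}+M_{\{P',Q'\}}.
\end{gather*}
The fixed pairs are $\tilde v=v+\ep_1v_1$ and $\tilde w=w+\ep_1w_1$, with $M_1v=0$ and $w^{\mathsf T}M_1=0$. The trace is
\[
 e_\ell\bigl(\pm\tr(w^{\mathsf T}M_{12}v+w_1^{\mathsf T}M_2v+w^{\mathsf T}M_2v_1)\bigr).
\]
Summing over $v_1,w_1\in k^s$ gives a factor $|k|^{2s}$ and imposes $M_2v=0$ and $w^{\mathsf T}M_2=0$. The sign is absorbed by $w\mapsto-w$. Thus \eqref{eq:X} is the sum of the traces of $\mathcal N$ over the admissible points of the fibre.

Admissibility is constant on geometric components. It remains to show that $\mathcal N$ has no stable cohomology on an admissible component $Y^\circ$.

\subsection{A braid with nontrivial monodromy}

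Put $\Theta=\langle\theta_1,\theta_2\rangle$ and $\mathbf M=V_R\oplus V_{R_1}^\vee$. At a point of $Y^\circ$, choose cocycles for $\hat v$ and $\tilde w$. They define a tuple in $\Gamma=\mathbf M\rtimes(G\times\Theta)$. Let $H$ be the group that it generates.

The ordinary entries have trivial $\Theta$-component and meet every class of $c$. The labelled entries supply generators of $\Theta$. Hence $H$ surjects onto $G\times\Theta$. After changing the cocycles by coboundaries, Lemma~\ref{lem:groups} gives $H=\Lambda\rtimes(G\times\Theta)$. The ordinary entries lie in the classes $c'_j$, which generate $N=\Lambda\rtimes G$.

\begin{lemma}\label{lem:braid}
If $\min n_j$ is large, the orbit of this tuple contains a tuple for which some braid has the following properties. It fixes the corresponding point of $Y^\circ$, it preserves the $N$-conjugacy class of every entry, and it acts nontrivially on $\mathcal N$.
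\end{lemma}
\begin{proof}
We first recall how to compute the Poincar\'e pairing. Form the central extension of $V_{R_1}\oplus V_{R_1}^\vee$ by $R_1$ with cocycle
\[
 \tfrac12\bigl(\langle x,x'^*\rangle-\langle x',x^*\rangle\bigr).
\]
The group $G\times\Theta$ acts linearly on it and fixes its centre. In the semidirect product, an element $mgm^{-1}$, with $m\in V_{R_1}\oplus V_{R_1}^\vee$ and $g\in G\times\Theta$, has a canonical lift $\tilde mg\tilde m^{-1}$. This does not depend on $m$, because a lift of a vector fixed by $g$ commutes with $g$. For a tuple representing two parabolic classes, the product of the canonical lifts of its entries is central. Up to sign it equals the pairing of the two classes. This is the usual description of the cup product as an obstruction to lifting.

Pull this extension back to $\Gamma$. Let $\widetilde N$ be the subgroup generated by the canonical lifts of the elements of $\bigcup c'_j$. It surjects onto $N$, so it contains the commutators of lifts of elements of $\Lambda$.

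By admissibility, there is $m\in\Lambda$ whose reduction $(x,x^*)\in\Lambda_0$ satisfies $\tr\langle x,x^*\rangle\ne0$. The element $(\theta_1-1)m$ lies in $\Lambda$, and its image over $R_1$ is $(\ep_1x,-\ep_1x^*)$. The commutator of lifts of these two elements is
\[
 t=\pm2\ep_1\langle x,x^*\rangle.
\]
Since $\ell$ is odd, $\tr_1t\ne0$. As $\widetilde N$ is finite, there is a word $B$ in $\bigcup c'_j$ whose product in $\Gamma$ is one and whose canonical lifts have product $t$.

By Lemma~\ref{lem:moves}(ii), we may assume that our tuple begins with the block $B$ and that its remaining entries generate $H$. By Lemma~\ref{lem:moves}(i), some braid conjugates $B$ by $\theta_2\in H$ and leaves the other entries unchanged. It preserves all $N$-classes. It fixes $\rho$, the four characters, $\tilde v$ and $\tilde w$. It sends $\hat v$ to $\hat v+\ep_2\xi$, where the parabolic cocycle $\xi$ agrees with $\tilde v$ on the generators in $B$ and vanishes on the others.

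Now compute $\langle\xi,\tilde w\rangle$ by canonical lifts. The entries in $B$ contribute $t$. The lifts of the other entries lie in the subgroup $V_{R_1}^\vee\rtimes(G\times\Theta)$, which meets the centre $R_1$ trivially, so their product is one. Thus $\langle\xi,\tilde w\rangle=\pm t$, and the braid acts on $\mathcal N$ by $e_\ell(\pm\tr_1t)\ne1$.
\end{proof}

\subsection{Cancellation}

\begin{proof}[Proof of Proposition~\ref{prop:cancel}]
Let $\widehat Y$ be the component of $\Hur$ containing the tuple above, and let $Z'$ be its image in $\Hur'$. Let $Y'$ be its image in the fibre product of $Y^\circ$ and $Z'$ over the configuration space. We have connected finite covers
\[
 \widehat Y\longrightarrow Y'\longrightarrow Z',\qquad Y'\longrightarrow Y^\circ.
\]
The system $\mathcal N$ is trivial on $\widehat Y$, where the lift $\hat v$ is given. It is nontrivial on $Y'$ by Lemma~\ref{lem:braid}. Hence $H^i(Y')\oplus H^i(Y',\mathcal N^{\pm1})$ embeds in $H^i(\widehat Y)$.

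For fixed $i$ and large $\min n_j$, Theorem~\ref{thm:LL}(b) shows that the composite
\[
 H^i(Z')\longrightarrow H^i(Y')\longrightarrow H^i(\widehat Y)
\]
is an isomorphism. So $H^i(Y',\mathcal N^{\pm1})=0$, and therefore $H^i(Y^\circ,\mathcal N^{\pm1})=0$. In every degree, these groups embed in $H^i(\widehat Y)$, so \eqref{eq:betti} bounds their total dimension over all components. The sum of the traces of $\mathcal N$ over the admissible components is thus $o(q^n)$.

The group $\Gamma$ does not depend on $\PP$. Only the number $d$ of labelled points does, and $C_0$ is independent of $d$. So the same $q_0$ serves for every $\PP$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

The count of the family is in Lemma~\ref{lem:count}, so we need only prove \eqref{eq:main}.

Let $\Sigma(\rho,x)$ be the sum of \eqref{eq:X} over all of $W^4$. For an admissible pair $(v,w)$, split $W$ into the at most $|k|^{2s}$ fibres of $\iota$. This pair contributes
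\[
 |k|^{2s}|W|^4\sum_{U,U'}\|1_{U\times U'}\,e_\ell(\beta_{v,w})\|_\square^4
\]
to $\Sigma$, where $U$ and $U'$ run over the fibres. All terms are nonnegative. The triangle inequality for the box norm and H\"older's inequality give
\begin{equation}\label{eq:lower}
 \Sigma(\rho,x)\ge|k|^{-10s}|W|^4\,\|e_\ell(\beta_{v,w})\|_\square^4
\end{equation}
for every admissible pair.

The quadruples with a repeated prime contribute at most $6|k|^{4s}|W|^3$ to $\Sigma$. By Proposition~\ref{prop:cancel}, Lemma~\ref{lem:moments} and Cauchy--Schwarz,
\begin{equation}\label{eq:Sigma}
 \sum_{\rho\in\FF(\bn)}\E_x\Sigma(\rho,x)\ll\mu^3q^n
\end{equation}
when $\min n_j$ is large in terms of $\PP$. The implied constant is independent of $\PP$.

Fix $\varepsilon>0$. By Lemma~\ref{lem:moments}, we can choose $s_0$ so that at most $\varepsilon q^n$ members of $\FF(\bn)$ have $s>s_0$. Take $\delta$ and $m$ from Proposition~\ref{prop:cube}. Call $(\rho,x)$ \emph{good} if $s\le s_0$, $|W|\ge\mu/2$, and every admissible pair in $k^s\times k^s$ is $\delta$-uniform.

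Admissibility is stable under multiplying $w$ by $\F_\ell^\times$. So Lemma~\ref{lem:moments}, \eqref{eq:lower} and \eqref{eq:Sigma} show that the average over $x$ of the number of $\rho\in\FF(\bn)$ that are not good is at most
\[
 \varepsilon q^n+O\bigl(|k|^{10s_0}\delta^{-4}\mu^{-1}q^n\bigr).
\]
Choose $\PP$ so large that $\mu\ge2/\delta$ and that this bound is at most $2\varepsilon q^n$.

There are $O(n^{b-1})$ vectors $\bn$ with sum $n$. Those with $\min n_j$ below a fixed bound contribute $o(n^{b-1}q^n)$ to $|\FF(n)|$ as $n\to\infty$, by Lemma~\ref{lem:count}. They account for all of $\FF(n)\setminus\FF'(n)$. Hence for each large $n$ there is a choice of $x$ for which only $O(\varepsilon n^{b-1}q^n)$ members of $\FF(n)$ fail to be good members of $\FF'(n)$.

Consider a cube in $\FF'(n)$ that contains a good member $\rho$. By Lemma~\ref{lem:admissible}, its matrix $M$ satisfies the hypothesis of Proposition~\ref{prop:cube}. By \eqref{eq:det}, at most a proportion $\varepsilon$ of the cube has $\mathcal L(u,\rho_y)\in\pi^m\OO$. All other cubes consist of members that are not good. Therefore
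\[
 \#\{\rho\in\FF(n):\mathcal L(u,\rho)\in\pi^m\OO\}\ll\varepsilon n^{b-1}q^n
\]
for large $n$. This proves \eqref{eq:main}.\qed

\section{Sextic case}\label{sec:sextic}

In both applications we enlarge $\OO$ so that it contains a square root of every unit of $\Z_\ell$. Then $u=q^{-1/2}$ lies in $\OO^\times$, and $\OO$ is independent of $q$. We fix an embedding of $\OO$ in $\C$. Replacing geometric by arithmetic Frobenius conjugates the central value, so it does not affect vanishing.

\begin{proof}[Proof of Theorem~\ref{thm:sextic}]
Choose an odd prime $\ell\mid r$, and let $\OO$ contain the $r$th roots of unity. Take $V=\OO$, let $G$ be the group of these roots, and let $c$ be the set of its generators.

Since $r$ is not a power of $\ell$, the group $G$ has a nontrivial element of order prime to $\ell$. It is both a scalar and a reflection, so (H1) holds. For the same reason no generator is congruent to one modulo $\pi$, which gives (H2). For a generator $g_0$, at most one of the $\ell\ge3$ elements $\zeta^ig_0$ fails to be a generator. This gives (H3) for a suitable choice of $\zeta$.

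Class field theory identifies $\FF(n)$ with $\mathcal D_r(n)$. The Dirichlet $L$-function differs from the Artin $L$-function by the factor $1-q^{-s}$, which is nonzero at $s=1/2$. The first assertion now follows from Theorem~\ref{thm:main}.

If $r=6$ and $q\equiv5\pmod6$, then $b=1$. By \cite[\S5.1]{Hong}, $|\mathcal C_6(5m-5)|\sim c_qq^{2m}$ with $c_q>0$. So \eqref{eq:main} gives the limit through all admissible genera.
\end{proof}

\section{Tetrahedral, octahedral and icosahedral cases}\label{sec:exotic}

\begin{proof}[Proof of Theorem~\ref{thm:exotic}]
Fix the standard embedding $\overline G\subset\operatorname{PGL}_2(\C)$, which is unique up to conjugacy. Let $c$ be the set of all reflections with image in $\overline G$. Each nontrivial element of $\overline G$ has two lifts in $c$, obtained by scaling either eigenvalue to one. They have the same order as that element. The group $G$ generated by $c$ is finite, since its determinants are $60$th roots of unity. Its order divides a power of $30$. Take $\ell=3$, and realize $G$ on a lattice $V$ over a suitable $\OO$.

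The two lifts of an involution differ by $-1$, so $G$ contains $-1$ and reflections of order two. The commutator subgroup of $G$ lies in $\operatorname{SL}_2$ and contains a quaternion group of order eight, which acts irreducibly on $\bV$. This proves (H1).

The kernel of $G\to\GL(\bV)$ is a normal $3$-subgroup. It consists of scalars, because $\overline G$ has no nontrivial normal $3$-subgroup. So every reflection acts nontrivially on $\bV$. Rank cannot increase on reduction, and (H2) follows.

The two lifts of an element of order three have the form $g_0$ and $\zeta g_0$. Their determinants differ, so they are not conjugate. This proves (H3).

Now let $\rho\in\mathcal A_{\overline G}(n)$. As its conductor is square-free, each nontrivial inertia group is tame and is generated by a reflection. As $\rho$ is trivial at $\infty$, its image $G'$ is generated by inertia. After conjugation we therefore have $G'\subset G$, and $G'$ surjects onto $\overline G$.

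Suppose that $G'\ne G$. The conjugation action on $c$ factors through $\overline G$. Hence $c\cap G'$ is a union of some of the classes $c_j$, each of which is a single class of $G'$. It is a proper subset of $c$, so it has fewer than $b$ orbits under $g\mapsto g^q$. The upper bound in Lemma~\ref{lem:count} does not use (H1)--(H3). Applied to $G'$, it shows that there are $O(n^{b-2}q^n)$ such representations.

Each remaining isomorphism class is represented by at least one, and by boundedly many, members of $\FF(n)$. Conversely, every member of $\FF(n)$ lies in $\mathcal A_{\overline G}(n)$. The theorem follows from Theorem~\ref{thm:main}.
\end{proof}

\end{document}
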